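\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{{\cal F}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\Cov}{\mathop{\rm Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hspace{\fill}$\square$}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{{\bf Berry-Esseen theorem for uniformly mixing random variables under the classical moment conditions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Berry-Esseen theorem, with rate $n^{-1/2}$ and only three moments, for $\phi$-mixing random variables with linearly growing variances and $\phi(k)=O(k^{-a})$, $a>1/2$. The variables need not be bounded, stationary or Markovian. For this class, the result removes the logarithmic factor of Tikhomirov (1980) and the boundedness assumption of Rio (1996). With two moments only, we obtain the same truncated moment bound as for independent and identically distributed variables. Examples show that the exponent $1/2$ cannot be lowered for triangular arrays, and that Lyapunov's form of the inequality fails at every polynomial mixing rate.
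\end{abstract}

\section{Introduction}
Let $X_1,\ldots,X_n$ be centered and square integrable real random variables. Put $S_n=X_1+\cdots+X_n$ and $\sigma_n^2=\Var S_n$, and let $\Phi$ be the standard normal distribution function. We study
\[
\Delta_n=\sup_{x\in\R}\left|\P(S_n\le x\sigma_n)-\Phi(x)\right| .
\]
For independent and identically distributed variables, Berry (1941) and Esseen (1942) proved that $\Delta_n=O(n^{-1/2})$ when $\E|X_1|^3<\infty$. If only $\E X_1^2=1$ is assumed, then
\begin{equation}\label{iid}
\Delta_n\le C\,\E\left[X_1^2\min\left(1,|X_1|/\sqrt n\right)\right],
\end{equation}
see Katz (1963), Osipov (1966) and Feller (1968). We show that both statements remain true under the uniform mixing condition of Ibragimov (1962), with a slow polynomial rate (Theorem \ref{main} of Section \ref{arrays} and Theorem \ref{stat} of Section \ref{stationary}).

Earlier results for mixing sequences lose either in the rate or in the moment condition. Stein (1972) obtained the order $n^{-1/2}$ up to a power of $\log n$, with high moments and exponential mixing. Tikhomirov (1980) obtained $n^{-1/2}\log^2n$ with three moments and exponential strong mixing. Zuparov (1991) reached the order $n^{-\delta/2}$ with $2+\delta$ moments, for a restricted range of $\delta<1$. The closest result to ours is that of Rio (1996), who proved $\Delta_n=O(n^{-1/2})$ for {\it bounded} stationary sequences with $\sum k\phi(k)<\infty$. Three moments are known to suffice when more structure is available, namely for $\rho$-mixing Markov chains (Herv\'e \& P\`ene, 2010) and for Bernoulli shifts under coupling conditions (Jirak, 2016, 2023). More recently, Williams \& Hafouta (2026) treat statistics of non-stationary $\phi$-mixing variables when the polynomial rate is fast enough. Hafouta \& Lepp\"anen (2026) obtain optimal rates in the Wasserstein metric for bounded $\phi$-mixing sequences, and use the stronger $\psi$-mixing condition for unbounded ones. To our knowledge, the rate $n^{-1/2}$ under a third moment was not known for $\phi$-mixing sequences, even stationary ones with an exponential rate.

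The unbounded case cannot be reduced to the bounded one, because the lowest truncation level which in general costs $O(n^{-1/2})$ is $\sqrt n$. Moreover, $\phi$-mixing gives no uniform bound on conditional moments. A large jump may become likely precisely when the partial sum is close to the point $x\sigma_n$. Our main estimate (Lemma \ref{local}) controls this effect by following the partial sum backwards along dyadic times. It allows us to replace a block by an independent copy, at a cost proportional to the concentration function of the preceding sum (Lemma \ref{decouple}). We do this separately in each dyadic band of frequencies. Two ideas are borrowed. The halving recursion for characteristic functions is that of Utev (1990, 1991). Bounding the concentration function by the Kolmogorov distance itself, in order to close the estimate, is done as in Bolthausen (1982) and Rio (1996).

Section \ref{defs} fixes the notation and recalls the inequalities that we quote. Section \ref{examples} contains a class of processes covered by our results and two counterexamples. Section \ref{regression} deals with least squares estimation. The main theorem is proved in the Appendix.

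\section{Definitions}\label{defs}
An interval is a set of consecutive integers in $\{1,\ldots,n\}$. For an interval $I$, we write $|I|$ for its cardinality and $S_I=\sum_{i\in I}X_i$. Empty sums are zero. Let $\cF_i^j=\sigma(X_i,\ldots,X_j)$.

\begin{defn}
The uniform mixing coefficients of $X_1,\ldots,X_n$ are
\[
\phi(k)=\sup_j\sup\left\{|\P(B\,|\,A)-\P(B)|\,:\ A\in\cF_1^j,\ \P(A)>0,\ B\in\cF_{j+k}^n\right\},\quad k\ge1,
\]
with $\phi(k)=0$ for $k\ge n$. The definition for an infinite sequence is the same.
\end{defn}

Let $U$ be $\cF_1^j$-measurable and $V$ be $\cF_{j+k}^n$-measurable. If $1<p<\infty$ and $1/p+1/p'=1$, then (Ibragimov, 1962)
\begin{equation}\label{ibr}
|\Cov(U,V)|\le2\,\phi(k)^{1/p}\,\|U\|_p\,\|V\|_{p'} .
\end{equation}
For complex variables we put $\Cov(U,V)=\E UV-\E U\,\E V$, and (\ref{ibr}) holds with $8$ in place of $2$. Now let $U$ and $V$ be random vectors, and let $V^*$ be a copy of $V$ independent of $U$. The conditional law of $V$ given $\cF_1^j$ is almost surely within $\phi(k)$ of its law in total variation. Hence, for any real function $\Psi$ with $|\Psi(u,v)|\le H(u)$,
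\begin{equation}\label{tv}
|\E\Psi(U,V)-\E\Psi(U,V^*)|\le2\,\phi(k)\,\E H(U).
\end{equation}

Finally, suppose that $\phi(k)\le Kk^{-a}$ for some $a>0$, and let $Y_i$ be a centered function of $X_i$. For $q\ge2$ and any interval $I$,
\begin{equation}\label{ros}
\Big\|\sum_{i\in I}Y_i\Big\|_q\le C(q,K,a)\Big(|I|^{1/2}\max_{i\in I}\|Y_i\|_2+|I|^{1/q}\max_{i\in I}\|Y_i\|_q\Big).
\end{equation}
This Rosenthal inequality follows from Theorem 1.1 in Shao (1995), since the maximal correlation coefficients satisfy $\rho(k)\le2\phi(k)^{1/2}$. See also Utev (1991).

\section{Berry-Esseen theorem for triangular arrays of dependent random variables}\label{arrays}
The law of $(X_1,\ldots,X_n)$ may depend on $n$. We put
\[
\Lambda_n=\max_{1\le i\le n}\E\left[X_i^2\min\left(1,|X_i|/\sqrt n\right)\right].
\]

\begin{theo}\label{main}
Let $K,a,c_0$ be positive numbers and let $n\ge m_0\ge1$ be integers. Suppose that
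\begin{itemize}
\item[$(A_1)$] $\phi(k)\le Kk^{-a}$ for all $k\ge1$,
\item[$(A_2)$] $\E X_i=0$ and $\E X_i^2\le1$ for all $i$,
\item[$(A_3)$] $\Var S_I\ge c_0|I|$ for every interval $I$ with $|I|\ge m_0$.
\end{itemize}
Then the following bounds hold, with $C$ depending only on $K,a,c_0,m_0$ and $\delta$.
\begin{itemize}
\item[$(i)$] If $a>1/2$, then $\Delta_n\le C\Lambda_n$. In particular $\Delta_n\le Cn^{-1/2}\max_i\E|X_i|^3$.
\item[$(ii)$] If $0<\delta\le1$, $a>\delta/2$ and $\max_i\E|X_i|^{2+\delta}\le1$, then $\Delta_n\le Cn^{-\delta/2}$.
\end{itemize}
\end{theo}

\noindent{\bf Remark:}
\begin{itemize}
\item Part $(i)$ is the extension of (\ref{iid}). No conditional moment is assumed to be bounded, and the coefficients $\phi(k)$ need not be summable.
\item Rio's condition $\sum k\phi(k)<\infty$ implies $(A_1)$ with $a=2$. His theorem also applies to some bounded sequences which are not mixing, and we do not cover these.
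\item The bound in $(ii)$ is false for $a<\delta/2$ (Subsection \ref{sharp}). We do not treat the case $a=\delta/2$.
\end{itemize}

\section{Berry-Esseen theorem for stationary sequences}\label{stationary}
\subsection{The main result}
For stationary sequences, assumption $(A_3)$ only excludes the degenerate case.

\begin{theo}\label{stat}
Let $(X_i)_{i\in\Z}$ be strictly stationary, centered and square integrable. Suppose that $\phi(k)=O(k^{-a})$ for some $a>0$ and that $\sigma_n\to\infty$. Then $\sigma_n^2/n$ tends to some $\sigma^2>0$, and the following statements hold.
\begin{itemize}
\item[$(i)$] If $a>1/2$, then $\Delta_n=O\left(\E[X_1^2\min(1,|X_1|/\sqrt n)]\right)$.
\item[$(ii)$] If $0<\delta\le1$, $a>\delta/2$ and $\E|X_1|^{2+\delta}<\infty$, then $\Delta_n=O(n^{-\delta/2})$.
\item[$(iii)$] If $a>1/2$ and $\E|X_1|^3<\infty$, then
\[
\sup_{x\in\R}\left|\P(S_n\le x\sigma\sqrt n)-\Phi(x)\right|=O(n^{-1/2}).
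\]
\end{itemize}
\end{theo}

\noindent{\bf Remark:}\\
Let $a>1/2$ and $0<\delta<1$. Since $\sum_nn^{\delta/2-1}\min(1,|x|/\sqrt n)\le C|x|^\delta$, part $(i)$ shows that $\sum_nn^{\delta/2-1}\Delta_n$ converges when $\E|X_1|^{2+\delta}<\infty$. This extends the direct half of the theorem of Heyde (1967).

\subsection{Proof of Theorem \ref{stat}}
The conditions $\sum_j\rho(2^j)<\infty$ and $\sigma_n\to\infty$ imply that $\sigma_n^2/n$ has a positive finite limit (Bradley, 1981). Thus $(A_3)$ holds. Parts $(i)$ and $(ii)$ follow from Theorem \ref{main}, after multiplying the variables by a constant. With three moments, Lemma \ref{charf} below gives $|\sigma_{2m}^2/(2m)-\sigma_m^2/m|\le Cm^{-1/2}$. Summing over $m=2^jn$, $j\ge0$, we get $|\sigma_n^2/n-\sigma^2|\le Cn^{-1/2}$. Part $(iii)$ then follows from $(ii)$. \qed

\section{Examples}\label{examples}
\subsection{Example 1: processes with random memory}
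Let $(e_i,N_i)_{i\in\Z}$ be independent and identically distributed pairs, where $N_i$ is a nonnegative integer. Let
\[
X_i=H_{N_i}(e_i,e_{i-1},\ldots,e_{i-N_i})
\]
for some measurable functions $H_0,H_1,\ldots$ The event $\{N_i<i\mbox{ for all }i\ge k\}$ is independent of $(e_i,N_i)_{i\le0}$. On this event, $(X_i)_{i\ge k}$ is a function of $(e_i,N_i)_{i\ge1}$. Therefore
\[
\phi(k)\le\sum_{i\ge k}\P(N_0\ge i).
\]
Suppose that $\P(N_0\ge i)=O(i^{-b})$ for some $b>3/2$, that $X_1$ is centered with a third moment, and that $\sigma_n\to\infty$. Then $\Delta_n=O(n^{-1/2})$, with no regularity condition on the functions $H_l$.

\subsection{Example 2: the mixing rate cannot be lowered}\label{sharp}
Under $\P_0$, let $X_1,\ldots,X_n$ be independent ${\cal N}(0,1/4)$ variables, and let $G=2S_n/\sqrt n$. Fix a nonzero continuous even function $h$ with $|h|\le1$ and $\E_0h(G)=\E_0G^2h(G)=0$. Put $\theta=n^{-a}/2$, and let $\P$ have density $1+\theta h(G)$ with respect to $\P_0$.

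The variables are centered by symmetry. The density lies between $1-\theta$ and $1+\theta$. This gives $(A_2)$, $(A_3)$, $\E|X_i|^3\le1$ and $\phi(k)\le C\theta\le Ck^{-a}$ for $k<n$. The variance of $G$ is still $1$, so that
\[
\Delta_n=\theta\sup_x\left|\E_0\left[h(G)\one_{G\le x}\right]\right|=c\,n^{-a},\qquad c>0.
\]
Hence Theorem \ref{main}$(ii)$ fails for $a<\delta/2$, and Theorem \ref{main}$(i)$ fails for $a<1/2$.

\subsection{Example 3: Lyapunov's ratio is not an upper bound}
For independent variables, $\Delta_n\le C\ell_n$ with $\ell_n=\sigma_n^{-3}\sum_i\E|X_i|^3$. The next proposition explains why Theorem \ref{main} is not stated in this form.

\begin{pr}\label{lyap}
For every $a>0$ there is a constant $K$ such that $\Delta_n/\ell_n$ is unbounded over the centered finite sequences satisfying $(A_1)$.
\end{pr}

\noindent{\bf Proof of Proposition \ref{lyap}:}\\
Let $M\ge1$, let $g\ge M^{4a}$ be an even integer, and let $n=N+g$. Under $\P_0$, let the $X_i$ be independent centered Gaussian variables. The first $N$ have variance $1$. The last $g$, which we call heavy, have variance $M^2$. Fix a nonzero real even Schwartz function $\psi$ with $|\psi|\le1/2$, whose Fourier transform is supported in $\{1\le|t|\le2\}$. Let $\P$ have density proportional to $1+\psi(S_n/M)$ with respect to $\P_0$. This density lies in $[1/3,3]$, and the variables are centered by symmetry. Below, $C$ and $c$ depend only on $a$ and $\psi$.

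The convolution $\psi_v$ of $\psi$ with ${\cal N}(0,v)$ satisfies $\|\psi_v\|_1+\|\psi_v\|_\infty\le Ce^{-v/4}$. Fix $j$ and $k$. Let $V=X_{j+k}+\cdots+X_n$, and let $vM^2$ be the $\P_0$-variance of $X_{j+1}+\cdots+X_{j+k-1}$, so that $v\ge(k-1)/M^2$. Given $\cF_1^j$, the law of $(X_i)_{i\ge j+k}$ has a density proportional to $1+\psi_v((S_j+V)/M)$ with respect to its $\P_0$-law. To get $(A_1)$, it is therefore enough to prove
\[
D:=\sup_u\E_0|\psi_v((u+V)/M)|\le Ck^{-a}.
\]
If $V$ contains at least $g/2$ heavy variables, then $D\le Cg^{-1/2}\|\psi_v\|_1$. Otherwise $v\ge\min(k-1,g/2)$, and we use $D\le\|\psi_v\|_\infty$. In all cases,
\[
D\le Ce^{-k/4}+Cg^{-1/2}e^{-k/(8M^2)}\le Ck^{-a}.
\]

Now let $N\to\infty$ with $M$ and $g$ fixed. The normalizing constant and the ratio $\sigma_n^2/(N+gM^2)$ tend to $1$ exponentially fast. For $y>0$, it follows that
\[
\sqrt N\left(\P(0<S_n\le My)-\Phi(My/\sigma_n)+\tfrac12\right)\longrightarrow\frac M{\sqrt{2\pi}}\int_0^y\psi(s)\,ds .
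\]
Thus $\liminf\sqrt N\Delta_n\ge cM$, whereas $\limsup\sqrt N\ell_n\le C$. As $M$ is arbitrary, the proof is complete. \qed

\section{Application to least squares estimation}\label{regression}
Suppose that we observe $Y_i=\vartheta x_i+\xi_i$, $1\le i\le n$, where the $x_i$ are known and the errors $(\xi_i)_{i\in\Z}$ are strictly stationary and centered. The least squares estimator of $\vartheta$ is $\hat\vartheta_n=\sum x_iY_i/\sum x_i^2$. Let $s_n^2$ be its variance.

\begin{cor}\label{ls}
Suppose that $\E|\xi_0|^3<\infty$, that the errors satisfy $\phi(k)=O(k^{-a})$ for some $a>1/2$, and that their spectral density is bounded away from zero. Suppose also that $|x_i|\le1$ and that $\sum_{i\in I}x_i^2\ge c|I|$ for all intervals with $|I|\ge m_0$, where $c>0$. Then, for $n\ge m_0$,
\[
\sup_{x\in\R}\left|\P(\hat\vartheta_n-\vartheta\le xs_n)-\Phi(x)\right|\le Cn^{-1/2},
\]
where $C$ depends only on $c$, $m_0$ and the law of the errors.
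\end{cor}

\noindent{\bf Proof of Corollary \ref{ls}:}\\
Apply Theorem \ref{main} to $X_i=x_i\xi_i/\|\xi_0\|_3$. The lower bound on the spectral density gives $\Var S_I\ge c'\sum_{i\in I}x_i^2$, hence $(A_3)$. \qed

\section{Appendix}
We prove Theorem \ref{main}. Constants $C$ and $c$ are positive and depend only on $K,a,c_0,m_0,\delta$, and on an index when one is shown. By decreasing $a$, we may suppose that $a<1$.

We shall use two elementary devices. The first is {\it halving}. Let $e\ge0$ be a function of intervals, and let $D>0$ and $\eta>0$. Suppose that $e(I)\le D$ when $|I|=1$, and that
\begin{equation}\label{half}
e(I\cup J)\le e(I)+e(J)+Dm^{1-\eta}
\end{equation}
for all adjacent intervals $I,J$ of length at most $m$. Then $e(I)\le C_\eta D|I|$ for all $I$. Indeed, the numbers $e_j=2^{-j}\max_{|I|\le2^j}e(I)$ satisfy $e_{j+1}\le e_j+D2^{-j\eta}$.

The second is a {\it telescoping identity}. Let $I$ and $J$ be adjacent intervals, with $I$ on the left. Put $g_0=0$ and $g_j=2^{j-1}$ for $j\ge1$. Let $U_j$ be the sum over $I$ with its last $g_j$ indices removed, and $V_j$ the sum over $J$ with its first $g_j$ indices removed. For a function $\Psi$ on $\R^2$, write $\Psi_{i,l}=\Psi(U_i,V_l)$. Taking successive differences of $\Psi_{j,0}+\Psi_{0,j}-\Psi_{j,j}$, we get
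\begin{equation}\label{tele}
\Psi(S_I,S_J)=\Psi_{N,0}+\Psi_{0,N}-\Psi_{N,N}+\sum_{j=0}^{N-1}(\Theta_j+\Theta_j').
\end{equation}
Here $\Theta_j$ and $\Theta_j'$ both have the form
\begin{equation}\label{theta}
\Theta=\Psi(U+\alpha,V+\beta)-\Psi(U+\alpha,V)-\Psi(U,V+\beta)+\Psi(U,V),
\end{equation}
where $(U,\alpha,V,\beta)$ is respectively
\[
(U_{j+1},\,U_j-U_{j+1},\,V_{j+1},\,V_0-V_{j+1})\quad\mbox{and}\quad(U_j,\,U_0-U_j,\,V_{j+1},\,V_j-V_{j+1}).
\]
We say that these two terms have {\it scale} $g=2^j$. In a term of scale $g$, the variables $\alpha$ and $\beta$ are sums over intervals of length at most $g$. Moreover, the indices involved in $(U,\alpha)$ are at distance at least $g/2$ from those involved in $(V,\beta)$.

If $|I|,|J|\le m$, let $N$ be the least integer with $g_N\ge m$, so that $U_N=V_N=0$. Take $\Psi(u,v)=h_1(u)h_2(v)$, and subtract from (\ref{tele}) the same identity written with an independent copy of $(X_i)_{i\in J}$. Taking expectations gives
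\begin{equation}\label{covtele}
\Cov(h_1(S_I),h_2(S_J))=\sum\Cov\big(h_1(U+\alpha)-h_1(U),\,h_2(V+\beta)-h_2(V)\big),
\end{equation}
with two terms for each dyadic scale $g<2m$.

The core of the proof is the following particular case.

\begin{pr}\label{three}
Assume $(A_1)$ with $a>1/2$, $(A_2)$, $(A_3)$ and $\max_i\E|X_i|^3\le1$. Then $\Delta_n\le Cn^{-1/2}$.
\end{pr}

We first deduce the theorem from it.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:}\\
In case $(i)$, put $\delta=1$ and $\Lambda=\Lambda_n$. In case $(ii)$, put $\Lambda=n^{-\delta/2}$. In both cases $a>\delta/2$ and $\Lambda\ge\Lambda_n$. Let $p=2+\delta$ and $B=\Lambda\sqrt n$. By $(A_3)$, some $X_i$ has variance at least $c_0/m_0$, and this implies $B\ge c$. Since $\Delta_n\le1$, we may suppose that $\Lambda$ is smaller than any prescribed constant.

Put $T_i=X_i\one_{|X_i|>\sqrt n}$, $X_i''=T_i-\E T_i$ and $X_i'=X_i-X_i''$. Denote the corresponding sums by $T_I$, $S_I''$ and $S_I'$. We have
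\[
\E T_i^2\le\Lambda,\qquad\P(T_i\ne0)\le\Lambda/n,\qquad|\E T_i|\le\Lambda/\sqrt n,\qquad\E|X_i'|^3\le8B .
\]
By (\ref{ros}), $\Var S_I''\le C\Lambda|I|$. Hence $(X_i')$ satisfies $(A_3)$ with $c_0/4$ in place of $c_0$. Let $\sigma_n'^2=\Var S_n'$.

Let $b=\max(m_0,\lceil B^2\rceil)$, so that $b\le C\Lambda^2n\le n$. Cut $\{1,\ldots,n\}$ into $\nu=\lfloor n/b\rfloor$ intervals $I_1,\ldots,I_\nu$ with lengths in $[b,2b)$. By (\ref{ros}), the variables $Y_j=b^{-1/2}S'_{I_j}$ have third moments at most $C$. They satisfy $(A_3)$ with $m_0=1$ and another constant. For $2\le k\le\nu$ we have $b\ge k^{1/\delta-1}$. This is trivial if $\delta=1$, and otherwise follows from $b\ge n^{1-\delta}$ and $k\le n^\delta$. The mixing coefficients of $(Y_j)$ thus satisfy
\[
\phi_Y(k)\le K(kb/2)^{-a}\le Ck^{-a/\delta},\qquad a/\delta>1/2 .
\]
Proposition \ref{three}, applied to a constant multiple of $(Y_j)$, shows that the Kolmogorov distance between $S_n'/\sigma_n'$ and ${\cal N}(0,1)$ is at most $C\nu^{-1/2}\le C\Lambda$. Outside an event of probability at most $\Lambda$, the difference $S_n-S_n'$ is a constant bounded by $\Lambda\sqrt n$. Therefore
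\[
\sup_x|\P(S_n\le x\sigma_n')-\Phi(x)|\le C\Lambda .
\]

It remains to show that $|\sigma_n^2-\sigma_n'^2|\le Cn\Lambda$. As $\Var S_n''\le Cn\Lambda$, it is enough to prove
\begin{equation}\label{cross}
|\Cov(S_n',S_n'')|\le Cn\Lambda .
\end{equation}
Let $|I|,|J|\le g\le2n$. We have $\|T_J\|_2\le C(g\Lambda)^{1/2}$ and $\P(T_J\ne0)\le g\Lambda/n$. Since $1/p'-1/2=\delta/(2p)$, H\"older's inequality gives
\[
\|T_J\|_{p'}\le C(g\Lambda)^{1/2}(g\Lambda/n)^{\delta/(2p)} .
\]
By (\ref{ros}), $\|S_I'\|_p$ is at most $Cg^{1/2}B^{1/3}$ in case $(i)$, and at most $Cg^{1/2}$ in case $(ii)$. In both cases,
\[
\|S_I'\|_p\,\|T_J\|_{p'}\le C\Lambda\,g^{1+\delta/(2p)} .
\]
Now let $I,J$ be adjacent, in either order, with lengths at most $m\le n$. We use (\ref{covtele}) with $h_1(x)=h_2(x)=x$, with the variables $X_i'$ on $I$ and $T_i$ on $J$. By (\ref{ibr}) and $\phi^{1/p'}\le\phi^{1/p}$, a term of scale $g$ is at most $C\Lambda g^{1-\eta'}$, where $\eta'=(a-\delta/2)/p\in(0,1)$. Thus $|\Cov(S_I',S_J'')|\le C\Lambda m^{1-\eta'}$. The function $e(I)=|\Cov(S_I',S_I'')|$ therefore satisfies the halving conditions with $D=C\Lambda$, and (\ref{cross}) follows. \qed

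\medskip
From now on, the hypotheses are those of Proposition \ref{three}. We put
\[
\eta=\tfrac13\left(a-\tfrac12\right),\qquad\eps=\tfrac1{10}\left(a-\tfrac12\right),\qquad\chi_I(t)=\E e^{itS_I},\qquad\gamma_I(t)=e^{-t^2\Var S_I/2},
\]
and we write $\chi_n,\gamma_n$ when $I=\{1,\ldots,n\}$. The concentration of the partial sums is measured by the finite number
\[
Q_n=1+\max_{1\le k\le n}\ \sup_{x\in\R,\ h\ge1}\ \frac{\sqrt k}{h}\,\P(|S_k-x|\le h).
\]
Proposition \ref{three} rests on the next two lemmas.

\begin{lem}\label{charf}
If $I$ and $J$ are adjacent intervals of length at most $m$, then $|\Cov(S_I,S_J)|\le Cm^{1/2-\eta}$. For every interval $I$ and every $t\in\R$,
\[
|\chi_I(t)-\gamma_I(t)|\le C|I|\,|t|^3 .
\]
\end{lem}

\begin{lem}\label{decouple}
Let $k\ge0$, $m\ge1$ and $J=\{k+1,\ldots,k+m\}\subset\{1,\ldots,n\}$. Let $S_J^*$ be a copy of $S_J$ independent of $S_k$. For $f\in C^3(\R)$, put $\|f\|_{(m)}=\sum_{i=0}^3m^{(i-1)/2}\|f^{(i)}\|_{L^1(\R)}$. If this norm is finite, then
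\[
|\E f(S_k+S_J)-\E f(S_k+S_J^*)|\le C\,\frac{Q_n\,m^{-\eps/2}}{\sqrt{k+m}}\,\|f\|_{(m)} .
\]
\end{lem}

Their proofs come after that of the proposition.

\medskip
\noindent{\bf Proof of Proposition \ref{three}:}\\
Fix $A$ such that $e^{-c_0A^2/2}\le1/4$, and consider the bands
\[
{\cal B}_m=\{t:\ A\le\sqrt m\,|t|\le4A\}.
\]
By $(A_3)$ and Lemma \ref{charf}, there is a constant $m_*\ge m_0$ such that
\begin{equation}\label{contract}
|\chi_J(t)|\le1/2\quad\mbox{and}\quad\gamma_J(t)\le1/4\qquad\mbox{if }|J|=m\ge m_*\mbox{ and }t\in{\cal B}_m .
\end{equation}
Let $m_1\ge m_*$ be a power of $4$, to be chosen at the end, and let $\tau=A/\sqrt{m_1}$. No constant below depends on $m_1$.

The probability density proportional to $(\sin(y/4)/y)^4$ has a characteristic function $\kappa$ which is even, of class $C^2$, and supported in $[-1,1]$. Esseen's smoothing inequality with this kernel reads
\begin{equation}\label{smooth}
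\Delta_n\le2\sup_x\left|\frac1{2\pi}\int\kappa(t/\tau)\,\frac{\chi_n(t)-\gamma_n(t)}{-it}\,e^{-itx}\,dt\right|+\frac C{\tau\sigma_n}
\end{equation}
(the proof in Feller, 1971, Section XVI.3, applies to any fixed kernel). The last term is at most $C\sqrt{m_1/n}$.

Choose a smooth even function $\omega\ge0$, supported in $\{1\le|t|\le4\}$, with $\sum_{l\in\Z}\omega(2^lt)=1$ for $t\ne0$. We split the integral in (\ref{smooth}) by means of the functions $\omega(\sqrt m\,t/A)$, $m=4^l$. The terms with $m\le m_1$ vanish. By Lemma \ref{charf}, the terms with $m>n$ contribute at most
\[
C\int_{|t|\le4A/\sqrt n}nt^2\,dt\le Cn^{-1/2}.
\]
Fix now $x\in\R$ and $m=4^l$ with $m_1<m\le n$. The corresponding term is
\[
R_m=\E f(S_n)-\int u(t)\gamma_n(t)e^{-itx}dt,
\]
where
\[
u(t)=\frac{\kappa(t/\tau)\,\omega(\sqrt m\,t/A)}{-2\pi it},\qquad f(y)=\int u(t)e^{it(y-x)}dt .
\]

Let $\nu=\lfloor n/m\rfloor$ and $k_j=n-jm$. Put $J_j=\{k_j+1,\ldots,k_{j-1}\}$ for $1\le j\le\nu$, and $I_0=\{1,\ldots,k_\nu\}$. Let $S_{J_j}^*$ be mutually independent copies of the $S_{J_j}$, and let
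\[
f_j(y)=\E f(y+S_{J_1}^*+\cdots+S_{J_j}^*)=\int u_j(t)e^{it(y-x)}dt,\qquad u_j=u\,\chi_{J_1}\cdots\chi_{J_j}.
\]
The function $u_j$ is supported in ${\cal B}_m$. By (\ref{contract}) and $|\chi_{J_i}'|\le\E|S_{J_i}|\le C\sqrt m$,
\[
|u_j|\le C\sqrt m\,2^{-j},\qquad|u_j'|\le Cm(j+1)2^{-j}.
\]
The Cauchy-Schwarz inequality and Plancherel's identity give
\[
\|f_j\|_{L^1}\le Cm^{1/4}\left(\|u_j\|_{L^2}+m^{-1/2}\|u_j'\|_{L^2}\right)\le C\sqrt m\,(j+1)2^{-j}.
\]
The same computation applies to $(\sqrt m\,t)^iu_j(t)$ for $i\le3$. Hence $\|f_j\|_{(m)}\le C(j+1)2^{-j}$.

For $0\le j<\nu$, Lemma \ref{decouple} with $k=k_{j+1}$ bounds the difference $\E f_j(S_{k_j})-\E f_{j+1}(S_{k_{j+1}})$. Since $k_{j+1}+m=k_j\ge n/(j+1)$, we obtain
\begin{equation}\label{first}
|\E f(S_n)-\E f_\nu(S_{k_\nu})|\le C\,\frac{Q_nm^{-\eps/2}}{\sqrt n}\sum_{j\ge0}(j+1)^{3/2}2^{-j}\le C\,\frac{Q_nm^{-\eps/2}}{\sqrt n}.
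\end{equation}

The blocks are now independent. For $t\in{\cal B}_m$, Lemma \ref{charf} and (\ref{contract}) yield
\[
\Big|\chi_{I_0}(t)\prod_{j=1}^\nu\chi_{J_j}(t)-e^{-t^2v/2}\Big|\le C\nu2^{-\nu}m^{-1/2},\qquad v=\Var S_{I_0}+\sum_{j=1}^\nu\Var S_{J_j}.
\]
By Lemma \ref{charf} again, $|\sigma_n^2-v|\le2\sum_j|\Cov(S_{k_j},S_{J_j})|\le C\nu\sqrt n$. Both $v$ and $\sigma_n^2$ are at least $c_0\nu m$, so that
\[
|e^{-t^2v/2}-\gamma_n(t)|\le C\nu4^{-\nu}\sqrt n/m,\qquad t\in{\cal B}_m .
\]
We combine these two bounds with (\ref{first}), using $\|u\|_{L^1}\le C$ and $n\le2\nu m$. This gives
\[
|R_m|\le Cn^{-1/2}\left(Q_nm^{-\eps/2}+\nu^22^{-\nu}\right).
\]
Different values of $m$ correspond to different values of $\nu$. Summing over $m$, we conclude that
\begin{equation}\label{boot}
\sqrt n\,\Delta_n\le C\sqrt{m_1}+CQ_nm_1^{-\eps/2}.
\end{equation}

The same bound holds for $\sqrt k\,\Delta_k$ when $m_0\le k\le n$, because $X_1,\ldots,X_k$ satisfy the hypotheses and $Q_k\le Q_n$. For such $k$, we have $\P(|S_k-x|\le h)\le Ch/\sqrt k+2\Delta_k$. The indices $k<m_0$ contribute at most $\sqrt{m_0}$ to $Q_n$. Hence
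\[
Q_n\le C\sqrt{m_1}+CQ_nm_1^{-\eps/2}.
\]
We choose $m_1$ so that the last term is at most $Q_n/2$. Then $Q_n$ is bounded by a constant, and (\ref{boot}) proves the proposition. \qed

\medskip
To prove the two lemmas, we need some information on the tails of the sums. For $g\ge1$, say that a random variable $Y$ is {\it of order $g$} if $|Y|\le Y'+Y''$, where $Y',Y''\ge0$ and
\[
\|Y'\|_q\le C_q\,g^{1/2}\quad\mbox{for all }q<\infty,\qquad\|Y''\|_3\le Cg^{1/3}.
\]
A variable of order $g$ is also of any larger order. A sum of a bounded number of variables of order $g$ is of order $g$. On the event $\{|Y|>\lambda\}$, the larger of $Y'$ and $Y''$ is at least $|Y|/2>\lambda/2$. By Markov's inequality, for $\theta\ge1$ and every $q$,
\begin{align}
\P(|Y|>\theta\sqrt g)&\le Cg^{-1/2}\theta^{-3}+C_q\theta^{-q},\label{tail0}\\
\E\big[Y^2\one_{|Y|>\theta\sqrt g}\big]&\le Cg^{1/2}\theta^{-1}+C_q\,g\,\theta^{-q}.\label{tail2}
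\end{align}

\begin{lem}\label{order}
\begin{itemize}
\item[$(i)$] If $|I|\le g$, then $S_I$ is of order $g$.
\item[$(ii)$] Let $F$ be $\cF_1^j$-measurable and $G$ be $\cF_{j+k}^n$-measurable, with $k\ge g/2$. Suppose that each of $|F|$ and $|G|$ is bounded by the modulus of a product of one or two factors, with at most three factors in all. If these factors have orders $d_i\ge g$, then
\[
|\Cov(F,G)|\le Cg^{-1/2-\eta}\prod_id_i^{1/2}.
\]
\end{itemize}
\end{lem}

\noindent{\bf Proof of Lemma \ref{order}:}\\
$(i)$ Truncate the summands at level $g^{1/3}$ and center both parts. The bounded parts have variance at most $1$, and $q$-th absolute moment at most $2^qg^{(q-3)/3}$ for $q\ge3$. The other parts have variance at most $g^{-1/3}$ and third absolute moment at most $8$. It remains to apply (\ref{ros}) to each of the two sums.

$(ii)$ Divide each factor by $d_i^{1/2}$. Its first part then has bounded moments of all orders, and its second part has $L^3$ norm at most $Cg^{-1/6}$. Let $r\in\{1,2\}$ be the number of factors for $F$. Expanding the product, we get $|F|\le H_0+H_1$ with $H_0,H_1\ge0$, $\|H_0\|_q\le C_q$ and $\|H_1\|_{3/r}\le Cg^{-1/6}$. After conditioning on $\cF_1^j$, we may suppose that $H_0$ and $H_1$ are $\cF_1^j$-measurable. Then $F=F_0+F_1$, where $F_i=FH_i/(H_0+H_1)$ satisfies $|F_i|\le H_i$. Split $G=G_0+G_1$ in the same way.

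By (\ref{ibr}) with $p$ close to $1$, $|\Cov(F_0,G_0)|\le Cg^{-a/p}\le Cg^{-1/2-\eta}$. For the other three covariances we use (\ref{ibr}) with $p=3/r$. This is possible because there are at most three factors. Each of them is at most $Cg^{-a/3}g^{-1/6}=Cg^{-1/2-\eta}$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{charf}:}\\
Let $I,J$ be adjacent with lengths at most $m$, $I$ being on the left, and let $s=\Cov(S_I,S_J)$. By (\ref{covtele}) and Lemma \ref{order},
\[
|s|\le C\sum_gg^{1/2-\eta}\le Cm^{1/2-\eta},
\]
where $g$ runs over the dyadic scales smaller than $2m$.

Put $h(y)=e^{ity}-1-ity$. Then $|h(y)-h(z)|\le t^2|y-z|(|y|+|z|)$, and
\[
\chi_{I\cup J}(t)-\chi_I(t)\chi_J(t)+t^2s=\Cov\big(h(S_I),e^{itS_J}\big)+\Cov\big(itS_I,h(S_J)\big).
\]
Expand the two covariances by (\ref{covtele}). After division by $|t|^3$, a term of scale $g$ falls under Lemma \ref{order}$(ii)$, with two factors of order $g$ and one of order $2m$. Hence
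\[
|\chi_{I\cup J}(t)-\chi_I(t)\chi_J(t)+t^2s|\le C|t|^3\sqrt m\sum_gg^{1/2-\eta}\le C|t|^3m^{1-\eta}.
\]
Next, let $v=\Var S_I+\Var S_J$. Both $v$ and $v+2s$ lie in $[0,Cm]$. Since $1-e^{-y/2}\le\sqrt y$ for $y\ge0$,
\[
|\gamma_{I\cup J}(t)-\gamma_I(t)\gamma_J(t)+t^2s|=\frac{t^2}2\left|\int_v^{v+2s}\big(1-e^{-t^2z/2}\big)dz\right|\le C|t|^3m^{1-\eta}.
\]
It follows that $e(I)=\sup_{t\ne0}|t|^{-3}|\chi_I(t)-\gamma_I(t)|$ satisfies (\ref{half}) with $D=C$. For $|I|=1$, Taylor's formula gives $e(I)\le C$. We conclude by halving. \qed

\medskip
The last ingredient says that keeping a partial sum close to a given point cannot make a rare later event much more likely.

\begin{lem}\label{local}
Let $0\le k\le n$ and $m\ge1$ be integers, and let ${\cal G}$ be a $\sigma$-algebra independent of $\cF_1^n$. Let $Y$ and $Z$ be measurable with respect to $\cF_{k+1}^n\vee{\cal G}$, with $Y$ of order $m$ and $0\le Z\le1$. Then, for all $x\in\R$,
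\[
\E\left[Z\,\one_{|S_k+Y-x|\le\sqrt m}\right]\le\frac{CQ_n}{\sqrt{k+m}}\left(m^{1/2+\eps}\,\E Z+m^{-\eps}\right).
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{local}:}\\
Put $M_l=2^lm$, and let $L$ be the least $l\ge1$ with $M_l\ge k/2$. For $1\le l<L$, put $k_l=k+m-M_l$ and
\[
E_l=\left\{|S_{k_l}-x|\le2M_l^{1/2+\eps}\right\}.
\]
Let $E_L$ be the whole space. We have $k_l\ge(k+m)/4$ for $l<L$, and $M_L\ge(k+m)/3$. Thus, by the definition of $Q_n$,
\begin{equation}\label{El}
\P(E_l)\le CQ_nM_l^{1/2+\eps}(k+m)^{-1/2},\qquad1\le l\le L .
\end{equation}

For $l<L$, the variable $W_l=S_k-S_{k_l}+Y$ is of order $M_l$, and is measurable with respect to $\cF_{k_l+1}^n\vee{\cal G}$. Suppose that $|S_k+Y-x|\le\sqrt m$. Either $E_1$ occurs, or there is an $l<L$ such that $E_{l+1}$ occurs and $E_l$ does not. In the second case, $|W_l|>M_l^{1/2+\eps}$. Consequently,
\[
Z\,\one_{|S_k+Y-x|\le\sqrt m}\le Z\,\one_{E_1}+\sum_{l=1}^{L-1}\one_{E_{l+1}}\one_{|W_l|>M_l^{1/2+\eps}} .
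\]
The indices involved in $E_1$ precede those in $Z$ by at least $m$. Those involved in $E_{l+1}$ precede those in $W_l$ by at least $M_l$. After integrating out ${\cal G}$, the definition of $\phi$ bounds the expectation of the right-hand side by
\[
\P(E_1)\big(\E Z+\phi(m)\big)+\sum_{l=1}^{L-1}\P(E_{l+1})\Big(\P\big(|W_l|>M_l^{1/2+\eps}\big)+\phi(M_l)\Big).
\]
By (\ref{tail0}) with $q$ large, $\P(|W_l|>M_l^{1/2+\eps})\le CM_l^{-1/2-3\eps}$. Moreover $\phi(M)\le KM^{-1/2-10\eps}$ for all $M$. The lemma now follows from (\ref{El}) and $\sum_lM_l^{-2\eps}\le Cm^{-\eps}$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{decouple}:}\\
Use a smooth partition of unity on the scale $\sqrt m$ to write $f=\sum_{z\in\Z}f_z$, with $f_z$ supported in $[(z-1)\sqrt m,(z+1)\sqrt m]$. Then
\[
\sum_z\big(\|f_z\|_\infty+m\|f_z''\|_\infty\big)\le Cm\sum_z\|f_z'''\|_{L^1}\le C\|f\|_{(m)} .
\]
We may therefore suppose that $f$ is real, supported in $[x-\sqrt m,x+\sqrt m]$, and such that $|f|\le1$ and $|f''|\le1/m$. With $R=Q_n(k+m)^{-1/2}$, we have to bound the difference by $CRm^{-\eps/2}$.

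Let $(X_i^*)_{i\in J}$ be a copy of $(X_i)_{i\in J}$ independent of $\cF_1^n$. A star will indicate that this copy is used on $J$. Apply (\ref{tele}) to $I=\{1,\ldots,k\}$, $J$ and $\Psi(u,v)=f(u+v)$, where $N$ is the least integer with $g_N\ge m$. As $V_N=0$, the terms $\Psi_{0,N}$ and $\Psi_{N,N}$ are equal to their starred versions. There remain $\Psi_{N,0}$ and at most $C\log(2m)$ terms of the form (\ref{theta}). It is thus enough to prove that each of these terms $\Theta$ satisfies
\begin{equation}\label{each}
|\E\Theta-\E\Theta^*|\le CRm^{-\eps}.
\end{equation}

Put $k'=\max(k-g_N,0)$, so that $k'+m\ge(k+m)/3$. Each $U_i$, $i\le N$, is a partial sum $S_j$ with $k'\le j\le k$. If $j\ge m$ we use the definition of $Q_n$, and otherwise we bound the probability by $1$. This gives
\begin{equation}\label{conc}
\P(|U_i-x|\le h)\le CRh\qquad\mbox{for }h\ge\sqrt m .
\end{equation}
Furthermore, each of the sums $U_i+V_l$ and $U_i+V_l^*$ has the form $S_{k'}+Y$, where $Y$ is of order $m$ and involves only indices larger than $k'$.

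Let $\Theta$ be a term of scale $g<2m$, as in (\ref{theta}). Then $|\Theta|\le\min(4,|\alpha\beta|/m)$. Also, $\Theta$ vanishes unless one of the four arguments of $f$ is within $\sqrt m$ of $x$. Put $\lambda=\sqrt g\,m^{3\eps}$ and
\[
H=\left\{|\alpha|\le\lambda,\ |\beta|\le\lambda,\ |V|\le m^{1/2+\eps}\right\}.
\]
We have
\[
|\Theta|\one_H\le g\,m^{6\eps-1}\,\one_{|U-x|\le Cm^{1/2+3\eps}} .
\]
Apply (\ref{tv}) to the vectors $(U,\alpha)$ and $(V,\beta)$, and then (\ref{conc}). Since $a<1$ and $g<2m$,
\begin{equation}\label{good}
|\E[\Theta\one_H]-\E[\Theta^*\one_{H^*}]|\le Cg^{1-a}m^{6\eps-1}\,R\,m^{1/2+3\eps}\le CRm^{1/2-a+9\eps}=CRm^{-\eps}.
\end{equation}

On the complement of $H$, we use $Z=\min(1,|\alpha\beta|/m)\one_{H^c}$. The variable $W=|\alpha|+|\beta|$ is of order $g$, and $V$ is of order $m$. By (\ref{tail0}) and (\ref{tail2}) with $q$ large,
\[
\E Z\le\P\big(|V|>m^{1/2+\eps}\big)+m^{-1}\E\big[W^2\one_{W>\lambda}\big]\le Cm^{-1/2-3\eps}.
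\]
Now $|\Theta|\one_{H^c}$ is bounded by $4Z$ times a sum of four indicators $\one_{|S_{k'}+Y-x|\le\sqrt m}$, and $Z$ involves only indices larger than $k'$. Lemma \ref{local}, with $k'$ in place of $k$, gives
\[
\E\big[|\Theta|\one_{H^c}\big]\le CR\left(m^{-2\eps}+m^{-\eps}\right).
\]
The same bound holds for the starred term, with ${\cal G}=\sigma(X_i^*,\,i\in J)$. Together with (\ref{good}), this proves (\ref{each}) for the terms of the form (\ref{theta}).

Finally, let $\Theta=\Psi_{N,0}=f(U_N+V_0)$. The indices involved in $U_N$ and in $V_0$ are at distance at least $m$. Take $H=\{|V_0|\le m^{1/2+\eps}\}$, so that $|\Theta|\one_H\le\one_{|U_N-x|\le2m^{1/2+\eps}}$. By (\ref{tv}) and (\ref{conc}),
\[
|\E[\Theta\one_H]-\E[\Theta^*\one_{H^*}]|\le Cm^{-a}Rm^{1/2+\eps}\le CRm^{-\eps}.
\]
The contributions of $H^c$ and $(H^*)^c$ are bounded as before, by Lemma \ref{local} with $Z$ equal to the indicator of the event. This proves (\ref{each}) in the remaining case, and completes the proof of Lemma \ref{decouple} and of Theorem \ref{main}. \qed

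\end{document}
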